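\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The central limit problem in high dimensions]{The Central Limit Problem in High Dimensions: Optimal Dimension Growth and Optimal Exponent in Kolmogorov's Uniform Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the following question: ``\textit{If nothing is assumed about the distribution of $n$ iid random vectors in $\R^p$, how large may $p$ be for their sum to be close to an infinitely divisible law, uniformly over hyper-rectangles?}'' Let $\Delta_{n,p}$ be the error of the best such approximation for the worst distribution. Kolmogorov's uniform limit theorem says that $\Delta_{n,1}\to0$. We prove that $\Delta_{n,p}\to0$ if and only if $\log p=o(n^{1/2})$. Thus the critical rate found by Das and Lahiri for the normal approximation of independent, symmetric, light-tailed coordinates is also the critical rate of the general central limit problem, with arbitrary dependence and arbitrary tails. We also prove that $\Delta_{n,p}\le C(p\log(en))^Cn^{-2/3}$ with an absolute constant $C$. Together with Arak's lower bound, this gives $\Delta_{n,p}=n^{-2/3+o(1)}$ in every fixed dimension. For $p\ge2$ it improves Presman's bound of order $n^{-1/3}$ from 1973.
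\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Central Limit Theorem (CLT) is one part of the classical central limit problem, which asks what a sum of many independent terms can look like. The general answer, due to L\'evy and Khintchine, is the class of infinitely divisible laws. It contains the Gaussian, the Poisson and the stable laws. In high dimensions the Gaussian part of this theory is now well understood, but the general problem is not. A simple example shows what is missing. Suppose that each of $n$ observations consists of $p\gg n$ measurements. Some are Rademacher variables, some are indicators of rare events, some have Cauchy tails, and they depend on each other in an unknown way. No Gaussian law describes their sum. \textit{For how large a $p$ does some infinitely divisible law describe it, and how accurately?}

To be precise, let $X_1,\dots,X_n$ be independent and identically distributed (iid) random vectors in $\R^p$ with law $F$, so that their sum has law $F^{*n}$. Let
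\[
\mathcal A^{re}=\Big\{\prod_{j=1}^p\big([a_j,b_j]\cap\R\big):-\infty\le a_j\le b_j\le\infty\Big\}
\]
be the class of hyper-rectangles, and let $\mathcal D_p$ be the set of infinitely divisible laws on $\R^p$. Put
\begin{equation}\label{eq:def}
\rho(\mu,\mu')=\sup_{A\in\mathcal A^{re}}|\mu(A)-\mu'(A)|,\qquad
\Delta_{n,p}=\sup_F\inf_{D\in\mathcal D_p}\rho(F^{*n},D).
\end{equation}
The supremum in $\Delta_{n,p}$ is over all probability laws on $\R^p$.

Two lines of work bear on \eqref{eq:def}. The first is Gaussian approximation with growing $p$. Under moment conditions, Chernozhukov, Chetverikov and Kato (2013, 2017) proved the CLT over $\mathcal A^{re}$ for $\log p=o(n^{1/7})$. After many improvements, Lopes and Masini (2026) and Chernozhukov, Chetverikov, Kato and Koike (2026) reached rates close to $n^{-1/2}$ for arbitrary covariance matrices. For bounded standardized coordinates, the latter paper shows that the worst error has order $n^{-1/2}\log^{3/2}p$, up to a factor $\sqrt{\log n}$. Its lower bound holds even for symmetric summands. Das and Lahiri (2021) showed that more is possible for iid symmetric sub-Gaussian coordinates. There the CLT holds if $\log p=o(n^{1/2})$, and it fails for Rademacher coordinates if $\log p\ge n^{1/2+\delta}$.

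The second line keeps $p$ fixed and makes no assumption on $F$. Kolmogorov (1956) proved that $\Delta_{n,1}\le Cn^{-1/5}$. The exponent was raised to $1/3$ by Kolmogorov (1963), and Le Cam (1965) attained that rate with shifted compound Poisson laws. Arak (1981, 1982) found the exact order,
\begin{equation}\label{eq:arak}
cn^{-2/3}\le\Delta_{n,1}\le Cn^{-2/3};
\end{equation}
see Arak and Zaitsev (1988) for a full account. In several dimensions Presman (1973) proved $\Delta_{n,p}\le C_pn^{-1/3}$. G\"otze and Zaitsev (2021) give related bounds over polyhedra, with constants that depend on the number of faces. We know of no earlier bound on $\Delta_{n,p}$ with a better exponent for any $p\ge2$, and of none that applies when $p\gg n$.

We determine both the critical dimension and the exponent. First,
\begin{equation}\label{eq:R1}
\Delta_{n,p}\to0\quad\text{if and only if}\quad\log p=o(n^{1/2}).
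\end{equation}
This range needs no moment or covariance condition, and it is wider than the range in which Gaussian approximation is guaranteed even for bounded summands. Second,
\begin{equation}\label{eq:R2}
\Delta_{n,p}=n^{-2/3+o(1)}\quad\text{whenever}\quad p=n^{o(1)}.
\end{equation}

The proofs do not use characteristic functions. For sufficiency in \eqref{eq:R1}, we add one summand at a time and follow the most violated constraint of the rectangle. Exchangeability controls both the change in probability and the mass near the boundary. This argument is close in spirit to Kane's (2014) bound on the average sensitivity of an intersection of half-spaces, and to the Littlewood--Offord theorem for polytopes of O'Donnell, Servedio and Tan (2022). The coordinates are standardized by Huber's (1964) equations for location and scale. Necessity comes from Harris's (1960) correlation inequality.

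For \eqref{eq:R2} we follow Arak's principle that a concentrated sum must have arithmetic structure, and we extract the structure with dissociated sets, as in Tao and Vu (2009). An entropy argument of a kind familiar for random walks (Kaimanovich and Vershik (1983), Benjamini et al.\ (2015)) then measures how much each translation changes the law of the sum. This reduces the problem to a normed lattice of small rank, on which we construct the L\'evy measure directly.

Section \ref{sec:main} states the results, and Section \ref{sec:pf} proves them.

\section{Main Results}\label{sec:main}

Our only assumption is the following.
\begin{enumerate}[label=(A)]
\item $X_1,X_2,\dots$ are iid random vectors in $\R^p$, with law $F$.
\end{enumerate}
The coordinates may be dependent, discrete, degenerate or without a mean, and $F$ may change with $n$. The letters $c$ and $C$ denote positive absolute constants, whose values may change from line to line.

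\begin{theo}\label{theo:1}
Assume (A), and let $N$ be a Poisson variable with mean $n$, independent of the $X_i$. There is $a\in\R^p$ such that the infinitely divisible law $D$ of $na+\sum_{i=1}^N(X_i-a)$ satisfies
\[
\rho(F^{*n},D)\le C\Big(\frac{\log^2(2p)}{n}\Big)^{1/4}.
\]
\end{theo}

So a single classical construction, the shifted accompanying law, works for every $F$ when $\log p=o(n^{1/2})$. Could another infinitely divisible law, perhaps with a Gaussian component or with quite different jumps, work in higher dimensions? The next theorem rules this out.

\begin{theo}\label{theo:2}
For all $n\ge1$ and $p\ge4$ there is a law $F$ on $\{0,1\}^p$ such that
\[
\inf_{D\in\mathcal D_p}\rho(F^{*n},D)\ge c\min\Big\{1,\frac{\log^2p}{n}\Big\}.
\]
\end{theo}

Theorems \ref{theo:1} and \ref{theo:2} prove \eqref{eq:R1}. In particular, approximation fails at $\log p=\epsilon\sqrt n$ for every fixed $\epsilon>0$. In lower dimensions a different choice of $D$ is far more accurate.

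\begin{theo}\label{theo:3}
For all $n\ge1$ and $p\ge1$,
\[
cn^{-2/3}\le\Delta_{n,p}\le C\big(p\log(en)\big)^Cn^{-2/3}.
\]
\end{theo}

The lower bound is Arak's: it follows from \eqref{eq:arak}, because marginals of infinitely divisible laws are infinitely divisible. The upper bound gives \eqref{eq:R2}. We do not determine whether its logarithmic factor can be removed for fixed $p\ge2$. Nor do we determine the exact order of $\Delta_{n,p}$ between the bounds of Theorems \ref{theo:1} and \ref{theo:2}.

\section{Proofs of the Results}\label{sec:pf}

We write $\|\mu\|$ for the total variation norm of a signed measure, $\check\mu$ for its reflection in the origin, and $\delta_x$ for a point mass. For a finite positive measure $\nu$, $\CP(\nu)$ is the compound Poisson law with L\'evy measure $\nu$. Convolution with a probability law increases neither $\rho$ nor $\|\cdot\|$.

Put $\langle h_1,\dots,h_k\rangle=\{\sum_j y_jh_j:y_j\in\{-1,0,1\}\}$. The elements $h_1,\dots,h_k$ are \textit{dissociated} if their $2^k$ subset sums are distinct. They stay dissociated when we adjoin an element outside $\langle h_1,\dots,h_k\rangle$.

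\subsection{Auxiliary Lemmas}

Lemmas \ref{lem:huber} and \ref{lem:step} are used for Theorem \ref{theo:1}, and the others for Theorem \ref{theo:3}. Let $\psi(t)=\max\{-1,\min\{t,1\}\}$.

\begin{lem}\label{lem:huber}
Fix $q\in(0,1)$. If a real random variable $\xi$ has an everywhere positive density, there are $a\in\R$ and $h>0$ with
\begin{equation}\label{eq:huber}
\E\psi\big((\xi-a)/h\big)=0,\qquad \E\psi^2\big((\xi-a)/h\big)=q.
\end{equation}
The numbers $a$ stay bounded as $\xi$ ranges over a tight family.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:huber}:}
Suppose that $\xi_k$ is tight, that $(\xi_k,a_k,h_k)$ satisfies the first equation, and that $|a_k|+h_k\to\infty$. Along a subsequence, $(\xi_k-a_k)/h_k$ converges in probability to a constant in $[-\infty,\infty]$. The first equation forces this constant to be $0$. Hence $\E\psi^2((\xi_k-a_k)/h_k)\to0$. This proves the last assertion.

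By strict monotonicity, the first equation has a unique solution $a(h)$, which is continuous in $h$. The quantity $\E\psi^2((\xi-a(h))/h)$ tends to $0$ as $h\to\infty$, as just shown. It tends to $1$ as $h\to0$, since $\xi$ has no atoms. So it takes the value $q$. \qed

\begin{lem}\label{lem:step}
Assume (A), and suppose that $(X_{1j},a_j,h_j)$ satisfies \eqref{eq:huber} for each $j\le p$. Let $F_m$ be the law of $S_m=\sum_{i\le m}(X_i-a)$, and let $L=\log(2p)$. Then for $1\le m\le m'$,
\[
\rho(F_m,F_{m'})\le C\Big(m'-m+\frac1q\Big)\Big(\sqrt{\frac{qL}{m}}+\frac Lm\Big).
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:step}:}
It is enough to consider a bounded rectangle $A=\prod_j[\alpha_j,\beta_j]$. Let $M_m$ be the largest of the $2p$ numbers
\[
(S_{mj}-\beta_j)/h_j,\qquad(\alpha_j-S_{mj})/h_j\qquad(j\le p),
\]
and let $J_m\le2p$ be the first index at which it is attained. Then $S_m\in A$ if and only if $M_m\le0$. Let $x_{ik}$ be the contribution of $X_i$ to the $k$th number. Since $\psi$ is odd, $\E\psi(x_{ik})=0$ and $\E\psi^2(x_{ik})=q$. Write
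\[
M=M_m,\quad M'=M_{m+1},\quad s=\psi(x_{m+1,J_m}),\quad s'=\psi(x_{m+1,J_{m+1}}),
\]
and $d=\psi(M'-M)$. We have $x_{m+1,J_m}\le M'-M\le x_{m+1,J_{m+1}}$, so $s\le d\le s'$. For a nondecreasing function $w:\R\to[0,1]$ put
\begin{align}
\Gamma_w&=w(M')s'-w(M)s\nonumber\\
&=w(M')(s'-d)+\big(w(M')-w(M)\big)d+w(M)(d-s).\label{eq:three}
\end{align}
All three terms in \eqref{eq:three} are nonnegative.

Given $S_m$, the variable $s$ has mean $0$ and second moment $q$. Also $M'$ and $J_{m+1}$ are symmetric functions of $X_1,\dots,X_{m+1}$. Therefore
\begin{align}
\E\Gamma_w&=\frac1{m+1}\E\Big[w(M')\sum_{i\le m+1}\psi(x_{i,J_{m+1}})\Big]\nonumber\\
&\le\frac1{m+1}\E\max_{k\le2p}\Big|\sum_{i\le m+1}\psi(x_{ik})\Big|
\le C\Big(\sqrt{\frac{qL}m}+\frac Lm\Big)=:\gamma_m,\label{eq:gamma}
\end{align}
by Bernstein's inequality and a union bound.

We first bound the mass near the boundary. Take $w(t)=(1+\psi(t/2))/2$. If $|M|\le1$, then $w(M)\ge1/4$ and $(w(M')-w(M))d\ge d^2/4$. Since $0\le d-s\le2$, on this event
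\[
\Gamma_w\ge d^2/4+(d-s)^2/8\ge s^2/12.
\]
Taking expectations gives
\begin{equation}\label{eq:anti}
\PP(|M_m|\le1)\le12\gamma_m/q.
\end{equation}

Next let $\varphi(t)=\max\{0,\min\{t,1\}\}$, $w_0(t)=\mathbf 1\{t>0\}$, $w_1(t)=\mathbf 1\{t>1\}$ and $\chi=w_0(M)-w_1(M)$. Consider $\varphi(M')-\varphi(M)-\chi d$. It vanishes if $M$ and $M'$ lie in the same one of the intervals $(-\infty,0]$, $(0,1]$, $(1,\infty)$. Its absolute value is always at most $|d|$, because $\varphi(M')-\varphi(M)$ and $\chi d$ both lie between $0$ and $d$. So its absolute value is at most $\sum_{k=0}^1(w_k(M')-w_k(M))d$. Moreover $0\le\chi(d-s)\le w_0(M)(d-s)$. By \eqref{eq:three},
\[
|\varphi(M')-\varphi(M)-\chi s|\le\Gamma_{w_0}+\Gamma_{w_1}.
\]
As $\E\chi s=0$, we obtain $|\E\varphi(M_{m+1})-\E\varphi(M_m)|\le2\gamma_m$. Sum this over the steps from $m$ to $m'$. At the two ends use $|\PP(S_k\notin A)-\E\varphi(M_k)|\le\PP(|M_k|\le1)$ and \eqref{eq:anti}. \qed

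\begin{lem}\label{lem:inverse}
Suppose that the sum of $n$ independent copies of a real variable $\xi$ has an atom of mass at least $1/(4n^2)$. Let $k=\lceil\log_2(8n^2)\rceil$. Then there are $x,h_1,\dots,h_k\in\R$ with $\PP(\xi\notin x+\langle h_1,\dots,h_k\rangle)\le3k/n$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:inverse}:}
Let $\eta$ be the infimum of this probability over $x,h_1,\dots,h_k$. Generate the $i$th summand by drawing two independent copies $\xi_i',\xi_i''$ and choosing one with a fair coin. Go through the differences $\xi_i''-\xi_i'$ in order, and keep each one that lies outside the set $\langle\cdots\rangle$ generated by those already kept. While fewer than $k$ have been kept, the next is kept with conditional probability at least $\eta$. So the probability of ending with fewer than $k$ is at most
\[
\PP(\mathrm{Bin}(n,\eta)<k)\le2^k(1-\eta/2)^n.
\]
If $k$ differences are kept, then, given all the pairs, each atom of the sum has mass at most $2^{-k}$. Hence $2^{1-k}\le1/(4n^2)\le2^{-k}+2^ke^{-\eta n/2}$. This gives $\eta\le(4\log2)k/n<3k/n$. \qed

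\medskip
In the next two lemmas and in the proof of Theorem \ref{theo:3}, put $\Lambda=p\log(en)$, and let $x\lesssim y$ mean $x\le C\Lambda^Cy$. Define
\[
m=\lfloor n/200\rfloor,\qquad G=F^{*m},\qquad\eps(z)=\|(\delta_z-\delta_0)*G\|\quad(z\in\R^p).
\]
The function $\eps$ is positive away from $0$, and it does not change when $F$ is translated. Nonzero vectors $g_1,\dots,g_r\in\R^p$ define a homomorphism $\pi:\Z^r\to\R^p$ and a norm on $\R^r$ by
\begin{equation}\label{eq:lift}
\pi(y)=\sum_jy_jg_j,\qquad|y|=\sum_j\eps(g_j)|y_j|.
\end{equation}
We write $\pi H$ for the image of a measure $H$ on $\Z^r$.

\begin{lem}\label{lem:structure}
Let $n\ge C\Lambda^C$ with $C$ sufficiently large. Suppose that each marginal of $F^{*n}$ has an atom of mass at least $1/(4n^2)$. After a translation of $F$, there are $g_1,\dots,g_r$, a law $H$ on $\{-1,0,1\}^r$ and a law $B_0$ on $\R^p$ such that $F=(1-q_0)\pi H+q_0B_0$ and
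\[
r\lesssim1,\qquad q_0\lesssim n^{-2/3},\qquad\sum_j\eps(g_j)\le n^{-1/6},\qquad\int|y|^2\,dH\lesssim\frac1n.
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:structure}:}
Apply Lemma \ref{lem:inverse} to each coordinate. This gives a set $\cK=x+\langle h_1,\dots,h_R\rangle\subset\R^p$ with $R\le C\Lambda$ and $F(\cK^c)\le3R/n\le1/4$. Let $F_{\cK}$ be $F$ conditioned on $\cK$. Put $l=\lfloor m/2\rfloor$ and $G_0=F_{\cK}^{*l}$. Except with probability $e^{-cn}$, at least $l$ of $m$ summands fall in $\cK$. Conditioning on which ones do, we get
\begin{equation}\label{eq:G0}
\eps(z)\le\|(\delta_z-\delta_0)*G_0\|+2e^{-cn}.
\end{equation}

Let $\xi_1,\dots,\xi_{l+1}$ be iid with law $F_{\cK}$, and let $T$ be their sum. It takes at most $(2l+3)^R$ values. By independence of the $\xi_i$, the mutual information $I$ satisfies
\[
(l+1)I(\xi_1;T)\le I(\xi_1,\dots,\xi_{l+1};T)\le R\log(2l+3).
\]
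Put $e(x)=\|\delta_x*G_0-\law(T)\|$. Pinsker's inequality gives $\int e^2\,dF_{\cK}\le2I(\xi_1;T)\lesssim1/n$. Let $x_0$ minimize $e$ on $\cK$. Then $\|(\delta_{x-x_0}-\delta_0)*G_0\|\le2e(x)$ on $\cK$. Translate $F$ and $\cK$ so that $x_0=0$. By \eqref{eq:G0},
\begin{equation}\label{eq:cost}
\int_{\cK}\eps^2\,dF\lesssim1/n.
\end{equation}

Every element of $\cK$ is now an integer combination of the $h_j$ with coefficients in $[-2,2]$. A dissociated subset of size $r$ therefore satisfies $2^r\le(4r+1)^R$, so $r\le R':=CR^2$. Let $\cK'=\{x\in\cK:\eps(x)\le n^{-1/6}/R'\}$. By \eqref{eq:cost} and Markov's inequality, $q_0:=1-F(\cK')\lesssim n^{-2/3}$.

List $\cK'$ in order of increasing $\eps$, and keep each element that lies outside the set $\langle\cdots\rangle$ generated by those already kept. The kept elements $g_1,\dots,g_r$ are dissociated, so $r\le R'$ and $\sum_j\eps(g_j)\le n^{-1/6}$. Each $x\in\cK'$ equals $\pi(y(x))$ for some $y(x)\in\{-1,0,1\}^r$ that uses only generators with $\eps(g_j)\le\eps(x)$. Thus $|y(x)|\le r\eps(x)$. Let $H$ be the law of $y(X_1)$ given $X_1\in\cK'$, and apply \eqref{eq:cost}. \qed

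\medskip
For any norm $|\cdot|$ on $\R^r$, let $\cU$ be the set of $C^4$ functions $u$ on $\R^r$ such that
\[
\|\partial_{z_1}\cdots\partial_{z_k}u\|_\infty\le|z_1|\cdots|z_k|\qquad(0\le k\le4,\ z_i\in\R^r).
\]
Here $\partial_z$ is the directional derivative, and the case $k=0$ means $\|u\|_\infty\le1$. Put $d_{\cU}(\mu,\mu')=\sup_{u\in\cU}|\int u\,d(\mu-\mu')|$.

\begin{lem}\label{lem:transfer}
Use the norm \eqref{eq:lift}, and suppose that $\sum_j\eps(g_j)\le n^{-1/6}$. For probability laws $\mu,\mu'$ on $\Z^r$,
\[
\|(\pi\mu-\pi\mu')*G^{*4}\|\le3d_{\cU}(\mu,\mu')+2n^{-2/3}.
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:transfer}:}
Let $f:\R^p\to[-1,1]$ be Borel, and put $v(y)=\int f(\pi(y)+x)\,G^{*4}(dx)$ for $y\in\Z^r$. Let $\nabla_j$ be the forward difference in the $j$th coordinate. Using one factor $G$ for each difference, we have
\begin{equation}\label{eq:diff}
\|\nabla_{j_1}\cdots\nabla_{j_k}v\|_\infty\le\eps(g_{j_1})\cdots\eps(g_{j_k})\qquad(0\le k\le4).
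\end{equation}
Let $b_k$ be the density of a sum of $k$ independent uniform variables on $[-\frac12,\frac12]$. Define the spline
\[
\mathcal Sv(x)=\sum_{y\in\Z^r}v(y)\prod_jb_6(x_j-y_j).
\]
We have $b_k'(t)=b_{k-1}(t+\frac12)-b_{k-1}(t-\frac12)$, and the integer translates of each $b_k$ sum to one. So every partial derivative of $\mathcal Sv$ of order at most four is an average of the corresponding differences of $v$. By \eqref{eq:diff}, $\mathcal Sv\in\cU$.

On $\Z^r$ we have $\mathcal Sv=Mv$ with $M=M_1\cdots M_r$, where $M_j$ averages in direction $j$ with weights $(1,26,66,26,1)/120$. If $D_j$ is the central second difference, then $1-M_j=-(\frac14+\frac1{120}D_j)D_j$. The first factor has norm less than one on bounded functions. Since $1-M=\sum_jM_1\cdots M_{j-1}(1-M_j)$, \eqref{eq:diff} gives
\[
\|(1-M)^2v\|_\infty\le\Big(\sum_j\eps(g_j)^2\Big)^2\le n^{-2/3}.
\]
The function $Mv$ also satisfies \eqref{eq:diff}. Hence $u=2\mathcal Sv-\mathcal SMv$ lies in $3\,\cU$, and on $\Z^r$ it equals $v-(1-M)^2v$. Integrate against $\mu-\mu'$ and take the supremum over $f$. \qed

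\medskip
The last lemma is the main construction. It is essential that the shift and all the jumps lie in the lattice, so that Lemma \ref{lem:transfer} applies.

\begin{lem}\label{lem:lattice}
Let $|\cdot|$ be a norm on $\R^r$, and let $\max\{r,1\}\le K\le n^{1/3}/6$. Let $Y$ have a law $H$ on $\Z^r$, with $|Y|\le n^{-1/6}$ and $\E|Y|^2\le K/n$. Let $A$ be the law of $Y$ given $|Y|\le n^{-1/3}$. Then $H\ge\frac56A$, and there are $s\in\Z^r$ and a finite measure $\nu\ge\frac n8H*\check A$ on $\Z^r$ such that
\[
d_{\cU}\big(H^{*n},\delta_s*\CP(\nu)\big)\le CK^Cn^{-2/3}.
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:lattice}:}
In this proof $\lesssim$ hides a factor $CK^C$. For an operator $\cL$, write $\cL=O(t)$ if $\sup_{u\in\cU}\|\cL u\|_\infty\lesssim t$. Write $\cL\equiv\cL'$ if $\cL-\cL'=O(n^{-2/3})$. Let $T_zu=u(\cdot+z)$ and $J_z=T_z-1-\partial_z$. By Taylor's formula, in a product of total order at most four, each $\partial_z$ or $T_z-1$ contributes a factor $|z|$, each $J_z$ contributes $|z|^2$, and each translation contributes $1$.

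If $\cL=\partial_s+\int(T_z-1)\,d\nu$, with $s\in\R^r$ and $\nu$ finite and positive, then $e^{\cL}$ averages translations against $\delta_s*\CP(\nu)$. For two such operators,
\[
e^{\cL}-e^{\cL'}=\int_0^1e^{t\cL}e^{(1-t)\cL'}(\cL-\cL')\,dt.
\]
So $\cL\equiv\cL'$ implies $e^{\cL}\equiv e^{\cL'}$.

Let $\mu=\E Y$ and $P=\E T_{Y-\mu}=1+\E J_{Y-\mu}$. Then
\[
e^{P-1}-P=(P-1)^2\int_0^1(1-t)e^{t(P-1)}dt=O(n^{-2}).
\]
Telescoping gives $(\E T_Y)^n=T_{n\mu}P^n\equiv e^{\cL_0}$, where $\cL_0=n\partial_\mu+n\E J_{Y-\mu}$. It remains to show that
\begin{equation}\label{eq:goal}
\cL_0\equiv\partial_s+\int(T_z-1)\,d\nu
\end{equation}
for some $s$ and $\nu$ as in the statement.

\smallskip
\emph{Step 1: Splitting by size.}
Write $H=(1-q)A+qB$, where $q=\PP(|Y|>n^{-1/3})\le Kn^{-1/3}\le1/6$. Let $V,V_1,\dots,V_4$ have law $A$ and let $W$ have law $B$, all independent. Put $a=\E V$, $b=\mu-a$ and $\nu_1=nq\,B*\check A$. Then
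\[
\E|V-a|^2\lesssim n^{-1},\qquad\E|V-a|^3\lesssim n^{-4/3},\qquad\E|V-a|^4\lesssim n^{-5/3}.
\]
The measure $\nu_1$ has mass $nq\lesssim n^{2/3}$ and is carried by $\{|z|\le2n^{-1/6}\}$. It satisfies
\begin{equation}\label{eq:nu1}
\int|z|^2d\nu_1\lesssim1,\qquad\int|z|\,d\nu_1\lesssim n^{1/3},\qquad\int z\,d\nu_1=nb,
\end{equation}
where the second bound follows from the first by Cauchy--Schwarz. In particular $|b|\lesssim n^{-2/3}$.

Put $Q_k=\E\partial_{V-a}^k/k!$. We have the three expansions
\begin{align*}
\E J_{Y-\mu}&=T_{-b}(1+\partial_b+\E J_{Y-a})-1=\E J_{Y-a}-\tfrac12\partial_b^2+O(|b|^3+|b|/n),\\
\E J_{V-a}&=Q_2+Q_3+O(n^{-5/3}),\\
\E[J_{W-V}\mid W]&=J_{W-a}+T_{W-a}\E J_{a-V}=J_{W-a}+Q_2+O\big(n^{-4/3}+|W-a|/n\big).
\end{align*}
By Jensen's inequality, $nq\,\E|W-a|\le\int|z|\,d\nu_1\lesssim n^{1/3}$. Since $\E J_{Y-a}=(1-q)\E J_{V-a}+q\E J_{W-a}$, it follows that
\begin{equation}\label{eq:split}
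\cL_0\equiv n\partial_\mu+n(1-2q)Q_2+n(1-q)Q_3+\int J_z\,d\nu_1-\frac n2\partial_b^2.
\end{equation}

\emph{Step 2: The small jumps.}
Define the positive measure
\[
\nu_0=\frac{n(1-3q)}4\,\law(V_1-V_2)+\frac{n(1-q)}{24}\,\law(3V_1-V_2-V_3-V_4).
\]
Both laws are centered and are carried by $\Z^r$. Up to $O(n^{-5/3})$, the mean of $T_z-1$ is $2Q_2$ under the first law and $12Q_2+24Q_3$ under the second. Hence
\begin{equation}\label{eq:small}
n(1-2q)Q_2+n(1-q)Q_3\equiv\int(T_z-1)\,d\nu_0.
\end{equation}

\emph{Step 3: The negative variance term.}
If $|x|\ge|y|$, then
\[
J_{x-y}=J_x-(T_x-1)\partial_y+T_xJ_{-y}=J_x+J_y-\partial_x\partial_y+O(|x|^2|y|).
\]
For a pair $(z,z')$, let $z^+$ be the member of larger norm and $z^-$ the other, with $z^+=z$ in case of a tie. Let $\nu_2$ be the image of $(2n)^{-1}\nu_1\otimes\nu_1$ under $(z,z')\mapsto z^+-z^-$. Take $(x,y)=(z^+,z^-)$ in the last display and integrate against $(2n)^{-1}\nu_1\otimes\nu_1$. By \eqref{eq:nu1} the error is $O(n^{-2/3})$, so
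\[
-\frac n2\partial_b^2\equiv\int J_z\,d\nu_2-q\int J_z\,d\nu_1.
\]
Together with \eqref{eq:split} and \eqref{eq:small}, this gives
\begin{equation}\label{eq:realshift}
\cL_0\equiv\partial_{s_0}+\int(T_z-1)\,d\big(\nu_0+(1-q)\nu_1+\nu_2\big),
\end{equation}
with $s_0=n\mu-(1-q)nb-\int z\,d\nu_2$. Since $qnb=(2n)^{-1}\iint(z^++z^-)\,d\nu_1d\nu_1$,
\[
s_0=na+\frac1n\iint z^-\,d\nu_1d\nu_1=na+\int z\,w(z)\,d\nu_1
\]
for a function $w$ with
\[
0\le w(z)\le\frac2n\nu_1\{z':|z'|\ge|z|\}\lesssim\min\{n^{-1/3},n^{-1}|z|^{-2}\}.
\]

\emph{Step 4: Moving the shift into the lattice.}
All jumps in \eqref{eq:realshift} lie in $\Z^r$, but $s_0$ need not. Let $\kappa(z)=\min\{\frac12,n^{-2/3}|z|^{-2}\}$. Then
\[
w\lesssim n^{-1/3}\kappa,\qquad\int|z|^4\kappa\,d\nu_1\lesssim n^{-2/3}.
\]
By Carath\'eodory's theorem for cones, there is a positive measure $\lambda=\sum_i\lambda_i\delta_{z_i}$, with at most $Cr^3$ atoms in the support of $\nu_1$, that agrees with $\kappa\nu_1$ on the following functions: all monomials of degree one, two or three; $|z|^4$; and the coordinates of $z\,w(z)/\kappa(z)$. Taylor's formula gives
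\[
\int(T_z-1)\kappa\,d\nu_1\equiv\int(T_z-1)\,d\lambda.
\]
We may thus replace $(1-q)\nu_1$ in \eqref{eq:realshift} by $(1-q-\kappa)\nu_1+\lambda$. Applying Carath\'eodory's theorem also to $na$, we get
\[
s_0=\sum_{j\le r}c_j'v_j+\sum_ic_iz_i,\qquad c_i=\lambda_i\frac{w(z_i)}{\kappa(z_i)}\lesssim n^{-1/3}\lambda_i,
\]
where $c_j'\ge0$ and the $v_j$ lie in the support of $A$. We treat the terms one at a time.
\begin{enumerate}[label=(\roman*)]
\item Since $|v_j|^2\le n^{-2/3}$, we have $c_j'\partial_{v_j}\equiv\lfloor c_j'\rfloor\partial_{v_j}+(c_j'-\lfloor c_j'\rfloor)(T_{v_j}-1)$.
\item If $\lambda_i<1$, then $c_i|z_i|^2\lesssim n^{-2/3}$, so $c_i\partial_{z_i}\equiv c_i(T_{z_i}-1)$.
\item If $\lambda_i\ge1$, take the mass $\alpha=\lceil c_i\rceil-c_i$ from the atom of $\lambda$ at $z_i$, and use
\[
c_i\partial_{z_i}+\alpha(T_{z_i}-1)\equiv\lceil c_i\rceil\partial_{z_i}+\frac\alpha6(T_{2z_i}-1)+\frac\alpha3(T_{-z_i}-1).
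\]
The two sides agree to third order, and $|z_i|^4\le16n^{-2/3}$.
\end{enumerate}
After these at most $CK^3$ replacements, the shift lies in $\Z^r$ and the jump measure $\nu$ is a positive measure on $\Z^r$. This proves \eqref{eq:goal}. Finally,
\[
\nu\ge\nu_0+(1-q-\kappa)\nu_1\ge\frac n8A*\check A+\frac{nq}3B*\check A\ge\frac n8H*\check A.
\]
The lemma is proved. \qed

\subsection{Proofs of the main results}\

\smallskip
\noindent{\bf Proof of Theorem \ref{theo:1}:}
We may assume that $n\ge2$ and $L=\log(2p)\le\sqrt n$. Suppose first that every marginal of $F$ has an everywhere positive density. Apply Lemma \ref{lem:huber} to each coordinate with $q=n^{-1/2}$. For $k\ge n/2$, Lemma \ref{lem:step} gives
\[
\rho(F_n,F_k)\le C\big(|k-n|+\sqrt n\big)L^{1/2}n^{-3/4}.
\]
We have $\E|N-n|\le\sqrt n$ and $\PP(N<n/2)\le4/n$. Averaging over $k=N$ and translating by $na$, we get $\rho(F^{*n},D)\le CL^{1/2}n^{-1/4}$.

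For general $F$, apply this to the convolution of $F$ with a centered Gaussian law of covariance $\sigma^2I_p$, and let $\sigma\to0$. By Lemma \ref{lem:huber}, the centers converge along a subsequence to some $a$. The two laws being compared then converge weakly to $F^{*n}$ and $D$. Every closed rectangle is a decreasing limit of rectangles that are continuity sets for both limits, so the bound passes to the limit. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{theo:2}:}
Let $I_1,I_2$ be disjoint sets of $m=\lfloor p/2\rfloor$ coordinates each, and define $\theta$ by $(1-\theta)^n=1/m$. To sample from $F$, choose $I_1$ or $I_2$ with a fair coin. Fill the chosen block with independent Bernoulli$(\theta)$ variables, and set all other coordinates to $0$. Let
\[
A_i=\{y\in\R^p:y_j>0\text{ for all }j\in I_i\},\qquad
\mathcal C(\mu)=\mu(A_1\cap A_2)-\mu(A_1)\mu(A_2).
\]
Fix $D\in\mathcal D_p$ and put $\rho=\rho(F^{*n},D)$. Then $\rho(F^{*2n},D^{*2})\le2\rho$. The sets $A_1$, $A_2$ and $A_1\cap A_2$ are increasing limits of rectangles, so
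\begin{equation}\label{eq:covclose}
|\mathcal C(F^{*2n})-\mathcal C(D^{*2})|\le6\rho.
\end{equation}

\emph{Bound on $\mathcal C(F^{*2n})$.}
Let $n+U$ of the $2n$ summands choose $I_1$. Given $U$, the events $A_1$ and $A_2$ are independent, with probabilities $g(U)$ and $g(-U)$, where
\[
g(t)=(1-m^{-1-t/n})^m,\qquad|t|\le n.
\]
This function is increasing. With $U'$ an independent copy of $U$ and $t_0=\sqrt n/2$,
\begin{align*}
\mathcal C(F^{*2n})&=\tfrac12\E\big[(g(U)-g(U'))(g(-U)-g(-U'))\big]\\
&\le-\PP(U\ge t_0)^2\big(g(t_0)-g(-t_0)\big)^2.
\end{align*}
The variable $U$ is symmetric, $\E U^2=n/2$ and $\E U^4\le3(n/2)^2$. So $\PP(U\ge t_0)\ge1/24$ by the Paley--Zygmund inequality. With $x=\exp(-\log m/(2\sqrt n))$, we have $g(t_0)-g(0)=\int_x^1(1-t/m)^{m-1}dt\ge(1-x)/e$. Since $\log m\ge\frac13\log p$,
\begin{equation}\label{eq:neg}
\mathcal C(F^{*2n})\le-c\min\{1,n^{-1}\log^2p\}.
\end{equation}

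\emph{Bound on $\mathcal C(D^{*2})$.}
Let $Y(t)$ be a right-continuous L\'evy process with $Y(1)\sim D$. Define
\[
\mathcal T=\{j:Y_j(t)=0\text{ for all }t\le2\},\qquad
E=\{Y_j(2)\le0\text{ for some }j\notin\mathcal T\}.
\]
We claim that $\PP(E)\le8\rho$. Divide $[0,2]$ into $2^k$ equal intervals. Let $E_k$ be the event that some coordinate $j$ has $Y_j(2)\le0$ and a nonzero increment on one of these intervals. By right-continuity, $E_k$ increases to $E$.

Choose half of the intervals uniformly at random. Let $Y'$ be the sum of their increments, and let $Y''=Y(2)-Y'$. Both vectors have law $D$. Since $F^{*n}([0,\infty)^p)=1$, the probability that one of them has a negative coordinate is at most $2\rho$.

Now fix a path in $E_k$ and a corresponding $j$. If $Y_j(2)<0$, then $Y_j'$ or $Y_j''$ is negative. If $Y_j(2)=0$, two of the intervals carry different increments of $Y_j$. With probability at least $1/2$, exactly one of these two is chosen, and exchanging them then changes $Y_j'$. So $Y_j'=-Y_j''\ne0$ with probability at least $1/4$. Hence $\PP(E_k)/4\le2\rho$, which proves the claim.

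A real L\'evy process can stay at $0$ on an initial interval with positive probability only if it is compound Poisson, possibly with rate zero. Let $I_0$ be the set of coordinates of this type. Almost surely, $\mathcal T$ consists of those $j\in I_0$ in which no jump occurs by time $2$. For each nonempty $J\subset I_0$, consider the event that some jump $z$ in $[0,2]$ has $\{j\in I_0:z_j\ne0\}=J$. These events are independent, because the jumps form a Poisson process. The events $A_i'=\{\mathcal T\cap I_i=\emptyset\}$ are increasing functions of their indicators. Harris's inequality therefore gives $\PP(A_1'\cap A_2')\ge\PP(A_1')\PP(A_2')$. Also
\[
\{Y(2)\in A_i\}\subset A_i'\subset\{Y(2)\in A_i\}\cup E.
\]
Thus $\mathcal C(D^{*2})\ge-8\rho$. With \eqref{eq:covclose} and \eqref{eq:neg}, this yields $14\rho\ge c\min\{1,n^{-1}\log^2p\}$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{theo:3}:}
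Only the upper bound remains. We may assume that $n\ge C\Lambda^C$ with $C$ large, since otherwise the bound is trivial.

\emph{Reduction to marginals with atoms.}
Let $S=\sum_{i\le n}X_i$. If $S_j$ has an atom of mass at least $1/n$, leave the $j$th coordinate unchanged. Otherwise let $Q(t)=\sup_x\PP(x\le S_j\le x+t)$. As $t\to0$, $Q(t)$ tends to the largest mass of an atom, and as $t\to\infty$ it tends to $1$. So there is $t>0$ with $Q(t)\le1/n<Q(2t)$.

Round each $X_{ij}$ down to the grid $(t/n)\Z$. The new sum $\widetilde S_j$ satisfies $0\le S_j-\widetilde S_j\le t$. This changes the probability of any rectangle by at most $2Q(t)\le2/n$. With probability more than $1/n$, $\widetilde S_j$ lies in a fixed interval of length $3t$, which contains at most $4n$ grid points. So $\widetilde S_j$ has an atom of mass at least $1/(4n^2)$.

At a total cost of $2p/n$ in $\rho$, we may therefore assume the hypothesis of Lemma \ref{lem:structure}. Translating $F$ is harmless, so we may write $F=(1-q_0)\pi H+q_0B_0$ as in that lemma. Let $Y\sim H$, and note that $|Y|\le\sum_j\eps(g_j)\le n^{-1/6}$.

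\emph{Approximation of half the sum.}
Let $k\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$, and let $M\sim\mathrm{Bin}(k,q_0)$. Then
\[
F^{*k}=\E\big[\pi(H^{*(k-M)})*B_0^{*M}\big].
\]
The law $H*\check H$ is centered. By Taylor's formula, convolving with it moves any law by at most $2\E|Y|^2$ in $d_{\cU}$. Hence
\[
d_{\cU}\big(H^{*(k-M)},H^{*k}*\check H^{*M}\big)\le2M\,\E|Y|^2,
\]
and the right side has mean $\lesssim n^{-2/3}$. Lemma \ref{lem:lattice}, with $k$ in place of $n$ and $K\lesssim1$, provides $A$, $s$ and $\nu$ with $d_{\cU}(H^{*k},\delta_s*\CP(\nu))\lesssim n^{-2/3}$. Apply Lemma \ref{lem:transfer} for each value of $M$, and average. This gives
\[
\Big\|\Big(F^{*k}-\delta_{\pi(s)}*\CP(\pi\nu)*\E\big[(B_0*\pi\check H)^{*M}\big]\Big)*G^{*4}\Big\|\lesssim n^{-2/3}.
\]
The binomial law of $M$ and the Poisson law with mean $kq_0$ differ by at most $2q_0$ in the norm $\|\cdot\|$ (Barbour and Hall (1984)). So the infinitely divisible law
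\[
D_k=\delta_{\pi(s)}*\CP\big(\pi\nu+kq_0\,B_0*\pi\check H\big)
\]
satisfies
\begin{equation}\label{eq:half}
\|(F^{*k}-D_k)*G^{*4}\|\lesssim n^{-2/3}.
\end{equation}

\emph{Removal of the factor $G^{*4}$.}
We have $\nu\ge\frac k8H*\check A$ and $\check H\ge\frac56\check A$. So the L\'evy measure of $D_k$ is at least $\frac k8F*\pi\check A$. The law $\CP(\frac k8F*\pi\check A)$ is a mixture of the laws $F^{*N}*(\pi\check A)^{*N}$, where $N$ is Poisson with mean $k/8$. Since $G^{*4}=F^{*4m}$ and $4m\le n/50$, we have $\PP(N<4m)\le e^{-cn}$. Thus $D_k$ is within $2e^{-cn}$, in the norm $\|\cdot\|$, of a probability law that has $G^{*4}$ as a convolution factor. The law $F^{*k}$ has this factor as well.

With $k=\lfloor n/2\rfloor$ and $k'=\lceil n/2\rceil$, it now follows from \eqref{eq:half} that
\begin{align*}
\|F^{*n}-D_k*D_{k'}\|&\le\|(F^{*k}-D_k)*F^{*k'}\|+\|(F^{*k'}-D_{k'})*D_k\|\\
&\lesssim n^{-2/3}.
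\end{align*}
The law $D_k*D_{k'}$ is infinitely divisible, and $\rho$ is bounded by the total variation norm. This proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{A81} Arak, T. V. (1981). On the convergence rate in Kolmogorov's uniform limit theorem, I and II. \textit{Theory Probab. Appl.} \textbf{26}.

\bibitem{A82} Arak, T. V. (1982). An improvement of the lower bound for the rate of convergence in Kolmogorov's uniform limit theorem. \textit{Theory Probab. Appl.} \textbf{27}.

\bibitem{AZ} Arak, T. V. and Zaitsev, A. Yu. (1988). Uniform limit theorems for sums of independent random variables. \textit{Proc. Steklov Inst. Math.} \textbf{174}.

\bibitem{BH} Barbour, A. D. and Hall, P. (1984). On the rate of Poisson convergence. \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{95}.

\bibitem{BDKY} Benjamini, I., Duminil-Copin, H., Kozma, G. and Yadin, A. (2015). Disorder, entropy and harmonic functions. \textit{Ann. Probab.} \textbf{43}.

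\bibitem{CCK13} Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \textit{Ann. Statist.} \textbf{41}.

\bibitem{CCK17} Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. \textit{Ann. Probab.} \textbf{45}.

\bibitem{CCKK} Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

\bibitem{DL} Das, D. and Lahiri, S. (2021). Central limit theorem in high dimensions: the optimal bound on dimension growth rate. \textit{Trans. Amer. Math. Soc.} \textbf{374}.

\bibitem{GZ} G\"otze, F. and Zaitsev, A. Yu. (2021). Convergence to infinite-dimensional compound Poisson distributions on convex polyhedra. \textit{Zap. Nauchn. Sem. POMI} \textbf{501}.

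\bibitem{Har} Harris, T. E. (1960). A lower bound for the critical probability in a certain percolation process. \textit{Proc. Cambridge Philos. Soc.} \textbf{56}.

\bibitem{Hub} Huber, P. J. (1964). Robust estimation of a location parameter. \textit{Ann. Math. Statist.} \textbf{35}.

\bibitem{KV} Kaimanovich, V. A. and Vershik, A. M. (1983). Random walks on discrete groups: boundary and entropy. \textit{Ann. Probab.} \textbf{11}.

\bibitem{Kane} Kane, D. M. (2014). The average sensitivity of an intersection of half spaces. \textit{Res. Math. Sci.} \textbf{1}.

\bibitem{K56} Kolmogorov, A. N. (1956). Two uniform limit theorems for sums of independent random variables. \textit{Theory Probab. Appl.} \textbf{1}.

\bibitem{K63} Kolmogorov, A. N. (1963). On the approximation of distributions of sums of independent summands by infinitely divisible distributions. \textit{Sankhy\=a Ser. A} \textbf{25}.

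\bibitem{LC} Le Cam, L. (1965). On the distribution of sums of independent random variables. In \textit{Bernoulli, Bayes, Laplace Anniversary Volume}. Springer.

\bibitem{LM} Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

\bibitem{OST} O'Donnell, R., Servedio, R. A. and Tan, L.-Y. (2022). Fooling polytopes. \textit{J. ACM} \textbf{69}.

\bibitem{Pr} Presman, E. L. (1973). On a multidimensional version of the Kolmogorov uniform theorem. \textit{Theory Probab. Appl.} \textbf{18}.

\bibitem{TV} Tao, T. and Vu, V. (2009). Inverse Littlewood--Offord theorems and the condition number of random discrete matrices. \textit{Ann. of Math.} \textbf{169}.

\end{thebibliography}

\end{document}
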